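\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bc}{\beta_{\rm c}}
\newcommand{\dc}{d_{\rm c}}
\newcommand{\Exp}[1]{\langle#1\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Critical two-point function for the planar Heisenberg model with power-law couplings:\\ The exponent $\eta=2-\alpha$ for all $\alpha<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the classical $O(N)$ model on $\Z^2$, with $N=3$ or $4$ and coupling $|x|^{-2-\alpha}$. Its critical two-point function $G_{\bc}$ has been predicted since the 1970s to decay with the random-walk exponent $\eta=2-\alpha$ for every $\alpha<2$. This includes the range $1<\alpha<2$, where the model is below its upper-critical dimension.

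We prove that $\eta=2-\alpha$ for all $\alpha\in(0,2)$, with no small parameter, in the following sense: $\sum_{|x|\le r}G_{\bc}(x)=O(r^\alpha)$, while $\sum_{x\ne o}|x|^{-\alpha}G_{\bc}(x)=\infty$. We also settle the marginal case $\alpha=2$. There the two-point function is of order $|x|^{-4}$ at every positive temperature, and $\bc$ diverges logarithmically as $\alpha\uparrow2$. The proof is based on second-order Ward identities for non-commuting rotations, which are almost orthogonal on different scales.
\end{abstract}

\tableofcontents

\section{Introduction and the main results}
\subsection{Introduction}
Consider a ferromagnet on $\Z^d$ whose coupling decays as $|x|^{-d-\alpha}$, and write its critical two-point function as $|x|^{2-d-\eta}$. The prediction of Fisher, Ma and Nickel \cite{fmn}, as amended by Sak \cite{sak}, is
\begin{align}\label{eq:sak}
\eta=\max\{2-\alpha,\eta_{\rm SR}\},
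\end{align}
where $\eta_{\rm SR}$ is the exponent of the short-range model. A log correction is expected at the crossover \cite{bpr}. According to \eqref{eq:sak}, $\eta$ sticks to its random-walk value even below the upper-critical dimension $\dc=2(\alpha\wedge2)$, where other exponents leave their mean-field values.

In high dimensions, Chen and Sakai verified \eqref{eq:sak} by the lace expansion for sufficiently spread-out Ising, self-avoiding walk and percolation models. They treated $\alpha\ne2$ in \cite{cs15} and the marginal case $\alpha=2$ in \cite{cs19}. Below $\dc$, Lohmann, Slade and Wallace \cite{lsw} proved sticking for the weakly coupled $|\varphi|^4$ model with $\alpha=(d+\varepsilon)/2$ and $\varepsilon$ small.

Without a small parameter, the inequality $\eta\ge2-\alpha$ is the classical infrared bound \cite{fils}. The difficulty is the opposite inequality. Inequalities of Simon type \cite{as,simon} give $\eta\le2-(\alpha\wedge1)$, which is sharp only for $\alpha\le1$; see \cite{panis} for the Ising model and \cite{bb,hut} for related results on percolation. For planar spin models, this argument stops exactly where the mean-field range ends.

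The planar Heisenberg model is a natural test of \eqref{eq:sak}. Polyakov \cite{pol} predicted that its nearest-neighbor version has no phase transition, and this was recently proved by OpenAI \cite{oai} and by Ding, Huang and Yang \cite{dhy}. One therefore expects $\eta=2-\alpha$ for all $\alpha<2$, and no transition at $\alpha=2$. Both expectations have been disputed. The expansion in \cite{lcd} finds a correction to $\eta=2-\alpha$ below $\dc$. The simulations in \cite{xiao} report $\eta=0.295(5)$ at $\alpha=7/4$, and a transition at positive temperature at $\alpha=2$.

In this paper, we prove the following for the planar $O(3)$ and $O(4)$ models.
\begin{itemize}
\item
The identity $\eta=2-\alpha$ holds for every $\alpha\in(0,2)$, with $\eta$ defined by \eqref{eq:eta} below. To our knowledge, this is the first proof of sticking throughout the non-mean-field range of a long-range spin model in dimension $d\ge2$.
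\item
At $\alpha=2$, the susceptibility is finite at every positive temperature. Thus the crossover occurs exactly at $\alpha=2$.
\end{itemize}

The idea of the proof is as follows. The cost of rotating the spins slowly in space is of order $K=1+\beta\sum_x|x|^{-\alpha}G(x)$, which is finite if $\eta>2-\alpha$. For each scale $s$, we build a second-order differential operator from two non-commuting rotations. It acts as a rotation on a pair of distant blocks, but it has mean zero on every observable of diameter at most $s$. Integration by parts turns it into a random variable $Y_s$ of size $O(K)$, and the mean-zero property makes the $Y_s$ almost orthogonal. Averaging over $n$ scales reduces the cost to $O(K^2/n)$. Hence distant blocks decorrelate, and the system cannot be critical.

That non-commuting rotations lower the cost of a twist on every scale is Polyakov's idea. We do not use the results of \cite{dhy,oai}, and we claim no novelty for what our argument gives for short-range couplings. What is needed here is a form of the mechanism that tolerates bonds of all lengths, controlled only through the unknown two-point function. The use of local Ward identities follows Aizenman and Simon \cite{as}, and spreading a rotation over many scales is familiar from the Mermin--Wagner theorem \cite{pf}.

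\subsection{The model and the main results}
\subsubsection{The long-range $O(N)$ model}
Throughout, $N\in\{3,4\}$ and $\alpha\in(0,2]$. Let $o$ be the origin, $|\cdot|$ the Euclidean norm and $|\cdot|_\infty$ the supremum norm. Distances and diameters refer to $|\cdot|_\infty$. The coupling $J$ is an even function on $\Z^2$ with $J(o)=0$ and
\begin{align}\label{eq:J}
0\le J(x)\le|x|^{-2-\alpha}\qquad[x\ne o].
\end{align}
We call $J$ the \emph{pure power law} if $J(x)=|x|^{-2-\alpha}$ for all $x\ne o$. We write $|J|=\sum_xJ(x)$.

For even $L$, let $\Lambda_L=(\Z/L\Z)^2$ and $J_L(x)=\sum_{m\in\Z^2}J(x+Lm)$. The spins $S_x=(S^1_x,\dots,S^N_x)$ are unit vectors. Let $\Exp{\cdot}_{L,\beta}$ be the probability measure whose density with respect to the uniform measure is proportional to
\begin{align}
\exp\bigg(\frac\beta2\sum_{x,y\in\Lambda_L}J_L(x-y)\,S_x\cdot S_y\bigg).
\end{align}
The two-point function and the susceptibility are
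\[
G_{L,\beta}(x)=\Exp{S_o\cdot S_x}_{L,\beta},\qquad\chi_L(\beta)=\sum_{x\in\Lambda_L}G_{L,\beta}(x),
\]
and the critical point is
\begin{align}
\bc=\sup\Big\{\beta\ge0:\sup_{\beta'\le\beta}\sup_L\chi_L(\beta')<\infty\Big\}.
\end{align}
We show in Section~\ref{ss:main} that $G_\beta=\lim_{L\to\infty}G_{L,\beta}$ exists for $\beta<\bc$. If $\bc<\infty$, then $G_{\bc}$ denotes any pointwise limit point of $G_\beta$ as $\beta\uparrow\bc$. Our results hold for every such limit point.

We regard configurations on $\Lambda_L$ as periodic configurations on $\Z^2$. A \emph{periodic state} at $\beta>0$ is a weak limit $\Exp{\cdot}$ of $\Exp{\cdot}_{L_j,\beta_j}$ with $L_j\to\infty$ and $\beta_j\to\beta$. It is invariant under translations and under $O(N)$, and we write $G(x)=\Exp{S_o\cdot S_x}$. By a diagonal argument, $G_{\bc}$ is the two-point function of a periodic state at $\bc$.

\subsubsection{The main results}
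\begin{theorem}\label{thm:main}
Let $J$ be the pure power law with $\alpha\in(0,2)$. Then $\bc\in(0,\infty)$, and there is a $C<\infty$ such that
\begin{gather}
\sum_{|x|\le r}G_{\bc}(x)\le Cr^\alpha\qquad[r\ge1],\label{eq:upper}\\
\sum_{x\ne o}|x|^{-\alpha}G_{\bc}(x)=\infty.\label{eq:lower}
\end{gather}
If $\alpha>1$, then also
\begin{align}\label{eq:pointwise}
G_{\bc}(x)\le C|x|^{\alpha-2}\qquad[x\ne o].
\end{align}
\end{theorem}

The upper bounds follow from reflection positivity by standard arguments. The new statement is \eqref{eq:lower}. Define
\begin{align}\label{eq:eta}
\eta=\sup\bigg\{s\in\R:\sum_{x\ne o}|x|^{s-2}G_{\bc}(x)<\infty\bigg\}.
\end{align}
If $G_{\bc}(x)=|x|^{-\eta'+o(1)}$ for some $\eta'$, then $\eta=\eta'$. Theorem~\ref{thm:main} immediately gives the following.

\begin{corollary}
For the pure power law, $\eta=2-\alpha$ for all $\alpha\in(0,2)$. For every $\varepsilon>0$, there are infinitely many $x$ with
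\begin{align}
G_{\bc}(x)\ge\frac{|x|^{\alpha-2}}{(\log|x|)^{1+\varepsilon}}.
\end{align}
If $1<\alpha<2$, then $\limsup_{|x|\to\infty}\log G_{\bc}(x)/\log|x|=\alpha-2$.
\end{corollary}

For $\alpha>1$, \eqref{eq:lower} and the Cauchy--Schwarz inequality also show that $\sum_xG_{\bc}(x)^2=\infty$. So the bubble condition does fail in this range.

The next theorem concerns the marginal case.

\begin{theorem}\label{thm:marginal}
If \eqref{eq:J} holds with $\alpha=2$, then $\bc=\infty$. For $J(x)=|x|^{-4}$ and every $\beta>0$, there are $c_\beta,C_\beta\in(0,\infty)$ such that
\begin{align}\label{eq:marginal}
c_\beta|x|^{-4}\le G_\beta(x)\le C_\beta|x|^{-4}\qquad[x\ne o].
\end{align}
Moreover, there are $c,C\in(0,\infty)$ such that the pure power law satisfies
\begin{align}\label{eq:bc}
c\log\frac2{2-\alpha}\le\bc\le C\log\frac2{2-\alpha}\qquad[1\le\alpha<2].
\end{align}
\end{theorem}

Both theorems rest on the following dichotomy, which holds at every temperature and does not require reflection positivity.

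\begin{theorem}\label{thm:gap}
Let $J$ satisfy \eqref{eq:J}, and let $G$ be the two-point function of a periodic state. Then either $\sum_{x\ne o}|x|^{-\alpha}G(x)=\infty$, or $G(x)=O(|x|^{-2-\alpha})$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item
The proof shows that the three bounds of Theorem~\ref{thm:main} hold for every periodic state in which $G$ tends to zero but is not summable. In particular, there is no power-law phase with a temperature-dependent exponent.
\item
The lower bound \eqref{eq:lower} is a summed one. It gives the predicted power along a sequence of scales, and we do not prove $G_{\bc}(x)\ge c|x|^{\alpha-2}$ for all $x$. Nor do we prove that long-range order holds for every $\beta>\bc$.
\item
We need $N\ge3$ to have non-commuting rotations. The restriction $N\le4$ comes only from the correlation inequality \eqref{eq:neg}.
\end{enumerate}
\end{remark}

\section{Analysis for local rotations}
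In Section~\ref{ss:known}, we collect the known inequalities that we use. In Section~\ref{ss:ward}, we set up the Ward identities, and in Section~\ref{ss:quad} we bound the random variables that appear in them.

We write $\|F\|_p=\Exp{|F|^p}^{1/p}$. Unless stated otherwise, constants $c,C\in(0,\infty)$ depend only on $\alpha$ and can be chosen uniformly in $\alpha\in[1,2]$.

\subsection{List of known facts}\label{ss:known}
For a finite list $A$ of sites, with repetitions allowed, let $S^a_A=\prod_{x\in A}S^a_x$.

\begin{proposition}[\cite{dun,gin,kpv}]\label{prop:corr}
Consider the $O(N)$ model, $N\in\{3,4\}$, on a finite set with nonnegative pair couplings and no external field. Every monomial in the components $S^a_x$ has nonnegative expectation. Moreover, for all lists $A,B$,
\begin{align}\label{eq:neg}
\Exp{S^a_AS^b_B}\le\Exp{S^a_A}\Exp{S^b_B}\qquad[a\ne b].
\end{align}
\end{proposition}

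We recall the reason. The first claim follows by expanding the Boltzmann weight. For the second, write $S_x=(v_x\cos\vartheta_x,w_x\sin\vartheta_x)$ with $\vartheta_x\in[0,\frac\pi2]$ and unit vectors $v_x\in\R^2$, $w_x\in\R^{N-2}$. Given $\vartheta$, the fields $v$ and $w$ are independent XY or Ising ferromagnets. By Ginibre's inequalities, the law of $\vartheta$ satisfies the FKG lattice condition, the conditional mean of $S^1_A$ decreases in $\vartheta$, and that of $S^3_B$ increases. This gives \eqref{eq:neg}.

As in \cite{bri}, rotation invariance and \eqref{eq:neg} imply the Gaussian inequality
\begin{align}
\Exp{S^1_xS^1_A}=\sum_{y\in A}\Exp{S^2_xS^2_yS^1_{A\setminus y}}\le\sum_{y\in A}\Exp{S^1_xS^1_y}\Exp{S^1_{A\setminus y}}.
\end{align}
Consequently, on the torus and in every periodic state,
\begin{gather}
\Big\|\sum_{x\in Q}S^a_x\Big\|_8\le C\Big\|\sum_{x\in Q}S^a_x\Big\|_2\qquad[Q\text{ finite}],\label{eq:hyper}\\
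\Cov(S_x\cdot S_y,S_z\cdot S_w)\le G(x-z)\,G(y-w)+G(x-w)\,G(y-z).\label{eq:leb}
\end{gather}

\begin{proposition}[\cite{fils}]\label{prop:IR}
For the pure power law, $\Exp{\cdot}_{L,\beta}$ is reflection positive with respect to the lines that bisect nearest-neighbor bonds. For nonzero $k\in\frac{2\pi}L\Z^2\cap(-\pi,\pi]^2$,
\begin{align}\label{eq:IR}
0\le\hat G_{L,\beta}(k)\le\frac N{\beta E(k)},\qquad\text{where }E(k)=\sum_{x\in\Z^2}J(x)(1-\cos k\cdot x).
\end{align}
\end{proposition}

Keeping only the nearest neighbors and the terms with $|x|_\infty\le1/|k|$ in $E(k)$, we get
\begin{align}\label{eq:E}
E(k)\ge c|k|^2\sum_{1\le j\le1\vee|k|^{-1}}j^{1-\alpha}\ge c|k|^\alpha\qquad[k\in[-\pi,\pi]^2].
\end{align}

\subsection{Ward identities}\label{ss:ward}
For each cyclic permutation $(a,b,c)$ of $(1,2,3)$, define the generator of rotations and the torque at $x$ by
\begin{align}
X^a_x=S^b_x\frac\partial{\partial S^c_x}-S^c_x\frac\partial{\partial S^b_x},\qquad
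\tau^a_x=\beta\sum_yJ(x-y)\big(S^b_xS^c_y-S^c_xS^b_y\big).
\end{align}
Generators at different sites commute, and
\begin{align}\label{eq:comm}
X^1_xX^2_x-X^2_xX^1_x=-X^3_x.
\end{align}
For finitely supported $f$, let $X^a(f)=\sum_xf(x)X^a_x$ and $\tau^a(f)=\sum_xf(x)\tau^a_x$. Then
\begin{align}\label{eq:tauf}
\tau^a(f)=\beta\sum_{x,y}J(x-y)\big(f(x)-f(y)\big)S^b_xS^c_y.
\end{align}
Integration by parts on the sphere gives the Ward identity
\begin{align}\label{eq:ward}
\Exp{X^a_xF}=-\Exp{\tau^a_xF}
\end{align}
on the torus. Since $\tau^a_x$ is continuous in the product topology, \eqref{eq:ward} holds in every periodic state for smooth functions $F$ of finitely many spins. It extends to sums of monomials of bounded degree with absolutely summable coefficients, such as polynomials in the torques.

For a finitely supported antisymmetric kernel $\kappa$ on $\Z^2\times\Z^2$, define
\begin{gather}
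D_\kappa=\sum_{x,y}\kappa(x,y)X^1_xX^2_y,\qquad
I_\kappa=\beta\sum_{x,y}J(x-y)\,\kappa(x,y)S^1_xS^2_y,\\
W_\kappa=\sum_{x,y}\kappa(x,y)\tau^1_x\tau^2_y+I_\kappa.\label{eq:W}
\end{gather}

\begin{lemma}
In every periodic state, and for every polynomial $F$,
\begin{gather}
\Exp{D_\kappa F}=\Exp{W_\kappa F},\label{eq:ward2}\\
\Exp{I_\kappa^2}\le\beta\sum_{x,y}J(x-y)\,\kappa(x,y)^2\Exp{S^1_xS^1_y}.\label{eq:dia}
\end{gather}
\end{lemma}

\begin{proof}
For $x\ne y$, two applications of \eqref{eq:ward} give
\[
\Exp{X^1_xX^2_yF}=\Exp{(\tau^1_x\tau^2_y+X^2_y\tau^1_x)F},\qquad X^2_y\tau^1_x=-\beta J(x-y)S^2_xS^1_y.
\]
Summing against the antisymmetric kernel $\kappa$ yields \eqref{eq:ward2}.

The bound \eqref{eq:dia} is the usual diamagnetic inequality. On a large torus, put $z_x=S^1_x+iS^2_x$, and let $Z(t)$ be the partition function with $S^1_xS^1_y+S^2_xS^2_y$ replaced by $e^{-it\kappa(x,y)}\bar z_xz_y$. By antisymmetry, the exponent is still real. When we expand the exponential, each term is a phase times its value at $t=0$, and that value has a nonnegative integral. Therefore $Z(t)\le Z(0)$ and $Z''(0)\le0$. The last inequality is \eqref{eq:dia} with $J_L$ in place of $J$. Now pass to the limit.
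\end{proof}

\subsection{Bounds on quadratic forms}\label{ss:quad}
Fix a periodic state. A \emph{scale} is a number in $\{1,4,16,\dots\}$, and an \emph{$r$-box} is a translate of $\{0,\dots,r-1\}^2$. For a scale $r$ and an $r$-box $Q$, let $M_Q=r^{-2}\sum_{x\in Q}S_x$ and
\begin{align}
u(r)=\Exp{|M_Q|^2},\qquad\lambda(r)=\beta r^{2-\alpha}u(r),\qquad K(r)=1+\sum_{\text{scales }s\le r}\lambda(s).
\end{align}
The quantity $\lambda(r)$ measures the interaction between two neighboring $r$-boxes through bonds of length about $r$. By convexity, $u$ is nonincreasing in the scale.

Let $H(r)=\sum_{|x|_\infty\le r}G(x)$. Since $r^2u(r)=\sum_xG(x)\prod_{i=1}^2(1-|x_i|/r)_+$, we have
\begin{align}\label{eq:uH}
\tfrac14H(r/2)\le r^2u(r)\le H(r).
\end{align}
Summing over scales shows that
\begin{align}\label{eq:Kfinite}
K(\infty)<\infty\quad\Longleftrightarrow\quad\sum_{x\ne o}|x|^{-\alpha}G(x)<\infty.
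\end{align}

\begin{lemma}\label{lem:quad}
Let $\ell\le r$ be scales, and let $B$ be a set of diameter at most $100r$. Suppose that $w(x,y)=0$ unless $x\in B$ or $y\in B$. For any components $a,b$, let $V=\beta\sum_{x,y}J(x-y)w(x,y)S^a_xS^b_y$.
\begin{enumerate}
\item[(i)] If $|w(x,y)|\le(1\wedge|x-y|_\infty/r)^2$, then $\|V\|_4\le CK(r)$.
\item[(ii)] If $|w|\le1$ and $w(x,y)=0$ for $|x-y|_\infty\le\ell$, then $\|V\|_4\le C(r/\ell)^2\lambda(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a scale $s$, let $V_s$ be the part of $V$ with $s/4<|x-y|_\infty\le s$, and let $w_s$ be the supremum of $|w|$ over these pairs. Put $t=s\wedge r$. The pairs that contribute to $V_s$ are covered by at most $C(r/t)^2(s/t)^2$ products $Q\times Q'$ of $t$-boxes.

Monomials have nonnegative expectation. Hence $\Exp{V_s^4}$ does not decrease if we replace each coefficient by an upper bound on its absolute value. By H\"older's inequality and \eqref{eq:hyper},
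\[
\Big\|\sum_{x\in Q}S^a_x\sum_{y\in Q'}S^b_y\Big\|_4\le Ct^4u(t).
\]
Together with \eqref{eq:J} and the triangle inequality, this gives
\[
\|V_s\|_4\le Cw_s\,\beta r^2s^{-\alpha}u(s\wedge r).
\]
In case (i), the right-hand side is at most $C\lambda(s)$ for $s\le r$, and at most $C(r/s)^\alpha\lambda(r)$ for $s>r$. In case (ii), only $s>\ell$ contributes, and $u(s\wedge r)\le u(\ell)$. Summing over $s$ proves both claims.
\end{proof}

We call a real function $f$ \emph{$r$-regular} if its support has diameter at most $100r$ and $|f(x)-f(y)|\le1\wedge|x-y|_\infty/r$ for all $x,y$. A superscript $[\ell]$ on a torque, or on an expression built from torques and $I_\kappa$, means that $J(z)$ is replaced by zero for $|z|_\infty>\ell$. The state itself is not changed.

\begin{lemma}\label{lem:torque}
If $\ell\le r$ are scales and $f$ is $r$-regular, then
\begin{align}
\|\tau^a(f)\|_4^2\le CK(r),\qquad\|\tau^a(f)-\tau^a(f)^{[\ell]}\|_4\le C(r/\ell)^2\lambda(\ell).
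\end{align}
\end{lemma}

\begin{proof}
The second bound follows from \eqref{eq:tauf} and Lemma~\ref{lem:quad}(ii). For the first, write $\tau=\tau^a(f)$ and $X=X^a(f)$. Then
\[
X\tau=-\frac\beta2\sum_{x,y}J(x-y)\big(f(x)-f(y)\big)^2\big(S^b_xS^b_y+S^c_xS^c_y\big),
\]
so $\|X\tau\|_2\le CK(r)$ by Lemma~\ref{lem:quad}(i). Applying \eqref{eq:ward} to the cube of $\tau$, we obtain
\[
\|\tau\|_4^4=-3\Exp{\tau\tau\,X\tau}\le3\|\tau\|_4^2\,\|X\tau\|_2.\qedhere
\]
\end{proof}

\section{Analysis for the two-point function}
In Section~\ref{ss:gap}, we deduce Theorem~\ref{thm:gap} from a decorrelation estimate (Proposition~\ref{prop:key}), which is proved in Section~\ref{ss:key}. Theorems~\ref{thm:main} and \ref{thm:marginal} are then proved in Sections~\ref{ss:main} and \ref{ss:marginal}, respectively.

\subsection{Proof of Theorem~\ref{thm:gap}}\label{ss:gap}
We begin with a finite-size criterion in the spirit of \cite{as,dct,simon}. For an integer $r\ge1$, in a periodic state or on a torus with $L>2r$, let
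\begin{align}\label{eq:Phi}
\Phi(r)=\beta H(r)\sum_{z\in\Z^2}J(z)\Big(1\wedge\frac{|z|_\infty}r\Big).
\end{align}
Since $1\wedge t\le t^{\alpha/3}$, we have $\Phi(r)\le C\beta r^{-\alpha/3}H(r)$.

\begin{lemma}\label{lem:simon}
Suppose that $\Phi(r)\le\frac12$ for some $r$. On the torus, this implies $\chi_L(\beta)\le2(2r+1)^2$. In a periodic state, it implies $G(x)=O(|x|^{-2-\alpha})$.
\end{lemma}

\begin{proof}
Let $f(x)=(1-|x|_\infty/r)_+$. On the torus, use the torus distance here and $J_L$ below. Applying \eqref{eq:ward} and \eqref{eq:tauf} to $F=S^1_oS^2_x$ gives
\[
\frac{1-f(x)}NG(x)=\beta\sum_{y,z}J(y-z)\big(f(y)-f(z)\big)\Exp{S^1_oS^1_yS^2_zS^2_x}.
\]
We drop the terms with $f(y)<f(z)$, which are nonpositive, and apply \eqref{eq:neg} to the others. The result is
\begin{align}\label{eq:simon}
G\le fG+w*G,\qquad w(z)=\beta\sum_yG(y)J(y-z)\big(f(y)-f(z)\big)_+,
\end{align}
where $\sum_zw(z)\le\Phi(r)\le\frac12$. On the torus, summing \eqref{eq:simon} gives $\chi_L(\beta)\le2H(r)\le2(2r+1)^2$.

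In a periodic state, $0\le G\le1$, so iteration gives $G\le\sum_{n\ge0}w^{*n}*f$. Also $w(z)\le C'(1+|z|)^{-2-\alpha}$, with $C'$ depending on $r$ and $\beta$. Among $n$ steps adding up to $x$, one has length at least $|x|/n$. Hence $w^{*n}(x)\le C'n^{3+\alpha}2^{1-n}|x|^{-2-\alpha}$ for $n\ge1$, and summing over $n$ completes the proof.
\end{proof}

The main step of the paper is the following.

\begin{proposition}\label{prop:key}
Suppose that a periodic state has $K(\infty)<\infty$. Then, as the scale $R$ tends to infinity,
\begin{align}
\sup_{Q,Q'}\Exp{M_Q\cdot M_{Q'}}=o\big(u(R)\big),
\end{align}
where the supremum is over pairs of $R$-boxes at distance greater than $R$.
\end{proposition}

Assume this for the moment, and suppose that $\sum_{x\ne o}|x|^{-\alpha}G(x)<\infty$. By \eqref{eq:Kfinite}, $K(\infty)<\infty$. Fix a scale $m\ge4$, and divide an $mR$-box into $m^2$ boxes of side $R$. Each of them is within distance $R$ of at most nine of them, itself included. For those pairs, we use $\Exp{M_Q\cdot M_{Q'}}\le u(R)$. For the other pairs, we use Proposition~\ref{prop:key}. This gives
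\[
u(mR)\le\big(9m^{-2}+o(1)\big)u(R)\qquad[R\to\infty].
\]
Therefore $\limsup_R\log u(R)/\log R\le-2+\log9/\log m$. Since $m$ is arbitrary, \eqref{eq:uH} yields $H(r)\le r^{o(1)}$, and so $\Phi(r)\to0$. We have shown that
\begin{align}\label{eq:imply}
\sum_{x\ne o}|x|^{-\alpha}G(x)<\infty\quad\Longrightarrow\quad\lim_{r\to\infty}\Phi(r)=0.
\end{align}
Theorem~\ref{thm:gap} now follows from Lemma~\ref{lem:simon}.\qed

\subsection{Decorrelation of distant blocks}\label{ss:key}
In this subsection, we prove Proposition~\ref{prop:key}. Write $K=K(\infty)$. Fix $n\ge1$ and, for a scale $R\ge4^{n+1}$, let
\[
\ell=4^{-n-1}R,\qquad\mathcal S=\{4\ell,4^2\ell,\dots,4^n\ell=R/4\}.
\]
Below, $o(1)$ refers to the limit $R\to\infty$ with $n$ fixed, and is uniform in $Q,Q'$. The constants $C$ do not depend on $n$. Since $K<\infty$, we have $\lambda(\ell)\to0$, and hence
\begin{align}\label{eq:small}
(R/\ell)^2\lambda(\ell)=o(1).
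\end{align}

Fix two smooth functions $f_0,\gamma:\R^2\to[0,1]$. The function $f_0$ equals 1 on $[0,1]^2$ and is supported in $(-1,2)^2$. The function $\gamma$ is even, equals 1 on $[-1,1]^2$ and is supported in $[-2,2]^2$. If $Q=x_0+\{0,\dots,R-1\}^2$, let $f(x)=f_0((x-x_0)/R)$. Then $f=1$ on $Q$, $f=0$ on $Q'$, and $f/C$ is $R$-regular. For $s\in\mathcal S$, define
\begin{align}
\kappa_s(x,y)=\big(f(x)-f(y)\big)\,\gamma\Big(\frac{x-y}s\Big),\qquad Y_s=W_{\kappa_s}-\tau^3(f).
\end{align}
The kernel $\kappa_s$ is antisymmetric and finitely supported. By \eqref{eq:ward} and \eqref{eq:ward2},
\begin{align}\label{eq:Y}
\Exp{Y_sF}=\big\langle\big(D_{\kappa_s}+X^3(f)\big)F\big\rangle
\end{align}
for every polynomial $F$. We will show that $Y_s$ has the following three properties.
\begin{enumerate}
\item[(i)]
$\Exp{Y_sM^1_QM^2_{Q'}}=-\frac1N\Exp{M_Q\cdot M_{Q'}}$.
\item[(ii)]
$\Exp{Y_sF}=0$ if $F$ is a polynomial in the spins in a set of diameter at most $s$.
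\item[(iii)]
$\|Y_s\|_2\le CK+o(1)$ and $\|Y_s-Y_s^{[\ell]}\|_2=o(1)$.
\end{enumerate}

These properties imply the proposition. Indeed, let $s'<s$ be in $\mathcal S$. Each monomial of $Y_{s'}^{[\ell]}$ involves a set of diameter at most $2s'+2\ell\le s$. By (ii) and (iii),
\[
\Exp{Y_sY_{s'}}=\big\langle Y_s\big(Y_{s'}-Y_{s'}^{[\ell]}\big)\big\rangle=o(1).
\]
Therefore the average $\bar Y=\frac1n\sum_{s\in\mathcal S}Y_s$ satisfies $\|\bar Y\|_2^2\le CK^2/n+o(1)$. By (i), H\"older's inequality and \eqref{eq:hyper},
\begin{align}
\Exp{M_Q\cdot M_{Q'}}\le N\|\bar Y\|_2\,\|M^1_Q\|_4\,\|M^2_{Q'}\|_4\le\Big(\frac{CK}{\sqrt n}+o(1)\Big)u(R).
\end{align}
Letting first $R\to\infty$ and then $n\to\infty$ gives the claim. It remains to prove (i)--(iii).

\paragraph{\it Proof of (i).}
The kernel $\kappa_s$ vanishes on $(Q\cup Q')^2$, because $f$ is constant on each box and the two boxes are more than $2s$ apart. Hence $D_{\kappa_s}(M^1_QM^2_{Q'})=0$. On the other hand, $X^3(f)(M^1_QM^2_{Q'})=-M^2_QM^2_{Q'}$. Now use \eqref{eq:Y} and $O(N)$ invariance.\qed

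\paragraph{\it Proof of (ii).}
Suppose that $F$ depends only on the spins in a set $\Delta$ of diameter at most $s$. Then $\kappa_s(x,y)=f(x)-f(y)$ on $\Delta^2$. Let $T^a=\sum_{x\in\Delta}X^a_x$. Separating the terms with $x=y$ and using \eqref{eq:comm}, we get
\begin{align}
\big(T^2X^1(f)-T^1X^2(f)\big)F&=\sum_{x,y\in\Delta}\big(f(x)X^2_yX^1_x-f(y)X^1_xX^2_y\big)F\nonumber\\
&=\big(D_{\kappa_s}+X^3(f)\big)F.
\end{align}
The functions $X^1(f)F$ and $X^2(f)F$ depend only on the spins in $\Delta$. On such functions, $T^1$ and $T^2$ generate global rotations, which preserve the state. So the left-hand side has expectation zero, and \eqref{eq:Y} gives the claim.\qed

\paragraph{\it Proof of (iii).}
By Lemma~\ref{lem:torque} and \eqref{eq:small}, both claims hold for the term $\tau^3(f)$. To treat $W_{\kappa_s}$, we cut it into pieces of size $s$. Fix a smooth $\omega$ supported in $[-1,1]^2$ with $\sum_{b\in\Z^2}\omega(\cdot-b)=1$, and let
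\[
\kappa_{s,b}(x,y)=\kappa_s(x,y)\,\omega\Big(\frac{x+y}{2s}-b\Big),\qquad W_b=W_{\kappa_{s,b}}.
\]
These kernels are antisymmetric, at most $C(R/s)^2$ of them are nonzero, and $W_{\kappa_s}=\sum_bW_b$.

First, we bound a single piece. With $t_b=(sb-x_0)/R$, we can write
\begin{gather*}
\kappa_{s,b}(x,y)=\frac sR\,h\Big(\frac xs-b,\frac ys-b\Big),\\
h(\xi,\xi')=\frac Rs\Big(f_0\big(t_b+\tfrac sR\xi\big)-f_0\big(t_b+\tfrac sR\xi'\big)\Big)\gamma(\xi-\xi')\,\omega\Big(\frac{\xi+\xi'}2\Big).
\end{gather*}
The function $h$ is supported in $[-2,2]^4$ and vanishes for $\xi=\xi'$. Since $s\le R$, it is bounded, together with each of its derivatives, uniformly in $s,R,b$. In particular,
\[
|\kappa_{s,b}(x,y)|\le C\frac sR\Big(1\wedge\frac{|x-y|_\infty}s\Big).
\]
By \eqref{eq:dia}, Lemma~\ref{lem:quad} and \eqref{eq:small},
\begin{align}\label{eq:Ibound}
\|I_{\kappa_{s,b}}\|_2\le C\frac sR\sqrt K,\qquad\|I_{\kappa_{s,b}}-I_{\kappa_{s,b}}^{[\ell]}\|_2=o(1).
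\end{align}

Next, expand $h$ in a Fourier series on $[-\pi,\pi]^4$. Its coefficients satisfy
\[
\sum_{p,q\in\Z^2}(1+|p|)(1+|q|)\,|\hat h(p,q)|\le C.
\]
Multiply the series by $\zeta(\xi)\zeta(\xi')$, where $\zeta$ is smooth, equals 1 on $[-2,2]^2$ and is supported in $[-3,3]^2$. Splitting the exponentials into real and imaginary parts, we obtain
\[
\kappa_{s,b}(x,y)=\frac sR\sum_\mu\theta_\mu\,\phi_\mu(x)\,\psi_\mu(y),\qquad\sum_\mu|\theta_\mu|\le C,
\]
where all $\phi_\mu$ and $\psi_\mu$ are $s$-regular. Thus the first term of \eqref{eq:W} for this kernel equals $\frac sR\sum_\mu\theta_\mu\tau^1(\phi_\mu)\tau^2(\psi_\mu)$. H\"older's inequality, Lemma~\ref{lem:torque}, \eqref{eq:small} and \eqref{eq:Ibound} now give
\begin{align}\label{eq:Wb}
\|W_b\|_2\le C\frac sRK,\qquad\|W_b-W_b^{[\ell]}\|_2=o(1).
\end{align}
The number of nonzero pieces is bounded in terms of $n$, so the second claim of (iii) follows.

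Finally, we show that distant pieces are almost orthogonal. The operator $D_{\kappa_{s,b}}$ differentiates only spins within distance $2s$ of $sb$. The polynomial $W_{b'}^{[\ell]}$ depends only on spins within distance $3s$ of $sb'$. If $|b-b'|_\infty>5$, then \eqref{eq:ward2} gives
\[
\Exp{W_bW_{b'}^{[\ell]}}=\Exp{D_{\kappa_{s,b}}W_{b'}^{[\ell]}}=0,
\]
and hence $\Exp{W_bW_{b'}}=o(1)$ by \eqref{eq:Wb}. There are at most $C(R/s)^2$ other nonzero pairs. Therefore
\[
\|W_{\kappa_s}\|_2^2\le C\Big(\frac Rs\Big)^2\Big(\frac sRK\Big)^2+o(1)=CK^2+o(1).
\]
This proves (iii), and with it Proposition~\ref{prop:key}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:main}
The first two steps apply to every $J$ satisfying \eqref{eq:J}.

\paragraph{\it Existence of $G_\beta$.}
Let $J'\ge0$ be even and summable, and let $\chi_L(\beta;t)$ be the susceptibility for the couplings $\beta J_L+tJ'_L$. By \eqref{eq:leb}, $\partial_t\chi_L(\beta;t)\le|J'|\,\chi_L(\beta;t)^2$. Hence
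\begin{align}\label{eq:double}
\chi_L(\beta;t)\le2\chi_L(\beta)\qquad\Big[0\le t\le\frac1{2|J'|\,\chi_L(\beta)}\Big].
\end{align}
Taking $\beta=0$ and $J'=J$ shows that $\bc\ge1/(2|J|)$.

Now let $\beta<\bc$ and $z\ne o$, and take $J'=\delta_z+\delta_{-z}$. The pressure $p_L(t)=L^{-2}\log Z$ of the perturbed model converges for each $t$ as $L\to\infty$, as is standard for summable couplings. Also $p_L'(0)=G_{L,\beta}(z)$. By \eqref{eq:leb} and \eqref{eq:double}, $0\le p_L''\le C'$ on an interval $[0,t_0]$, with $C'$ and $t_0>0$ independent of $L$. Thus $p_L'(0)$ is within $C't$ of $(p_L(t)-p_L(0))/t$ for every $t\in(0,t_0]$, and so it converges. The limit $G_\beta$ is summable by Fatou's lemma.

\paragraph{\it Proof of \eqref{eq:lower} whenever $\bc<\infty$.}
Suppose that the sum in \eqref{eq:lower} is finite. By \eqref{eq:imply}, there is an $r$ such that $\Phi(r)<\frac12$ for $G_{\bc}$. This strict inequality involves only finitely many values of the two-point function. So there are $\beta<\bc$, arbitrarily close to $\bc$, for which it holds for $G_\beta$, and hence for $G_{L,\beta}$ with all $L\ge L(\beta)$.

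For these $\beta$ and $L$, Lemma~\ref{lem:simon} gives $\chi_L(\beta)\le A$, where $A=2(2r+1)^2$ does not depend on $\beta$. By \eqref{eq:double}, $\chi_L\le2A$ on the interval $[\beta,\beta+1/(2|J|A)]$. For $L<L(\beta)$, we have the trivial bound $\chi_L\le L(\beta)^2$. Therefore $\bc\ge\beta+1/(2|J|A)$, which is a contradiction when $\beta$ is close enough to $\bc$.

\paragraph{\it Finiteness of $\bc$.}
From now on, $J$ is the pure power law with $\alpha<2$. We split the nonzero momenta into shells $|k|\approx2^{-i}$, each containing at most $CL^24^{-i}$ of them. Since $\sum_{j\le2^i}j^{1-\alpha}\ge c(i+1)2^{(2-\alpha)i/2}$, the bounds \eqref{eq:IR} and \eqref{eq:E} yield
\begin{align}\label{eq:sumrule}
1-\frac{\chi_L(\beta)}{L^2}=\frac1{L^2}\sum_{k\ne0}\hat G_{L,\beta}(k)\le\frac C\beta\sum_{i\ge0}\frac{2^{-(2-\alpha)i/2}}{i+1}.
\end{align}
If the right-hand side is less than 1, then $\chi_L(\beta)$ is unbounded in $L$. Hence $\bc<\infty$. For $\alpha\in[1,2)$, the series is at most $C\log\frac2{2-\alpha}$, which also proves the upper bound in \eqref{eq:bc}.

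\paragraph{\it Proof of \eqref{eq:upper} and \eqref{eq:pointwise}.}
In any periodic state, \eqref{eq:IR} and \eqref{eq:E} show that $\hat G$ is the sum of a point mass at $k=0$ and a nonnegative density bounded by $C\beta^{-1}|k|^{-\alpha}$. The point mass is absent if $G$ tends to zero, and in particular for $G_\beta$ with $\beta<\bc$. Since $|k|^{-\alpha}$ is integrable, $\hat G_{\bc}$ also has such a density and no point mass. Write $G=G_{\bc}$, and let
\[
F_r(t)=\Big|\frac1r\sum_{j=0}^{r-1}e^{ijt}\Big|^2\le1\wedge\frac{\pi^2}{(rt)^2}\qquad[|t|\le\pi].
\]
By scaling,
\[
u(r)\le C\int_{[-\pi,\pi]^2}F_r(k_1)F_r(k_2)\,|k|^{-\alpha}\,\mathrm{d}k\le Cr^{\alpha-2}.
\]
Together with \eqref{eq:uH}, this proves \eqref{eq:upper}.

For the pointwise bound, reflection positivity and the Cauchy--Schwarz inequality give
\[
G(i+j-1,m)^2\le G(2i-1,0)\,G(2j-1,0)\qquad[i,j\ge1,~m\in\Z].
\]
Taking $j=i+2$ and $m=0$ shows that $G(\cdot,0)$ is log-convex along the positive odd integers. Being bounded, it is nonincreasing there. Taking $j\in\{i,i+1\}$ then shows that $G(n,m)\le G(l,0)$ for every odd $l\in[1,n]$. Hence, for $n=|x|_\infty\ge2$ and $1<\alpha<2$,
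\[
G(x)\le\frac Cn\sum_{|l|<n}\Big(1-\frac{|l|}n\Big)G(l,0)\le C\int_{[-\pi,\pi]^2}\frac{F_n(k_1)}{|k|^\alpha}\,\mathrm{d}k\le C\int_{-\pi}^\pi\frac{F_n(t)}{|t|^{\alpha-1}}\,\mathrm{d}t\le Cn^{\alpha-2}.
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:marginal}}\label{ss:marginal}
In view of \eqref{eq:lower}, we need to show that $K(\infty)$ is finite at and near $\alpha=2$. For this, a single rotation suffices. The following Mermin--Wagner-type bound has the running quantity $K(r)$ in place of the bare stiffness, as suggested by renormalization-group flows such as that of \cite{gdrt}.

\begin{lemma}\label{lem:MW}
Let $\alpha\in[1,2]$. There is a $c_0\in(0,1)$ such that, in every periodic state and on every scale $r$,
\begin{align}
u(4r)\le\Big(1-\frac{c_0}{K(r)}\Big)u(r).
\end{align}
\end{lemma}

\begin{proof}
Divide a $4r$-box into sixteen $r$-boxes, and let $Q,Q'$ be two in opposite corners. Let $m=M^1_Q+iM^2_Q$ and $m'=M^1_{Q'}+iM^2_{Q'}$. The difference $u(r)-u(4r)$ is the expected empirical variance of the sixteen block averages. Hence
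\begin{align}\label{eq:var}
u(r)-u(4r)\ge c\|m-m'\|_2^2.
\end{align}
Let $f(x)=(1-\operatorname{dist}(x,Q)/r)_+$. This function is $r$-regular, and $X^3(f)m=im$ and $X^3(f)m'=0$. Put
\[
T=|m|^2+|m'|^2,\qquad\rho=\sqrt{T+u(r)},\qquad F=\frac{\operatorname{Im}(\overline{m'}m)}\rho.
\]
Then $|F|\le|m-m'|$ and $X^3(f)F=\operatorname{Re}(\overline{m'}m)/\rho$. We also have $T=2\operatorname{Re}(\overline{m'}m)+|m-m'|^2$ and $|m-m'|\le\sqrt2\rho$. Therefore, by \eqref{eq:ward} and Lemma~\ref{lem:torque},
\[
\Exp{T/\rho}\le2\|\tau^3(f)\|_2\|F\|_2+\sqrt2\,\|m-m'\|_2\le C\sqrt{K(r)}\,\|m-m'\|_2.
\]
On the other hand, $\Exp T=4u(r)/N\ge u(r)$, and $\Exp{\rho^3}\le Cu(r)^{3/2}$ by \eqref{eq:hyper}. The Cauchy--Schwarz inequality then gives
\[
\Exp{T/\rho}\ge\frac{\Exp T^2}{\Exp{T\rho}}\ge c\sqrt{u(r)}.
\]
Thus $\|m-m'\|_2^2\ge cu(r)/K(r)$, and \eqref{eq:var} completes the proof.
\end{proof}

Let $\alpha\in[1,2]$ and $K_*(\beta)=(1+\beta)e^{2\beta/c_0}$. We claim that, in every periodic state at $\beta$,
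\begin{align}\label{eq:Kstar}
(2-\alpha)K_*(\beta)\le\frac{c_0}6\quad\Longrightarrow\quad K(\infty)\le K_*(\beta).
\end{align}
We argue by induction, starting from $\lambda(1)=\beta$ and $K(1)=1+\beta$. Suppose that $K(r)\le K_*(\beta)$. Since $4^{2-\alpha}\le1+3(2-\alpha)$, Lemma~\ref{lem:MW} gives
\[
\lambda(4s)\le\Big(1-\frac{c_0}{2K(s)}\Big)\lambda(s)
\]
for all scales $s\le r$. Consequently,
\[
\log\frac{K(4s)}{K(s)}\le\frac{\lambda(4s)}{K(s)}\le\frac{\lambda(s)}{K(s)}\le\frac2{c_0}\big(\lambda(s)-\lambda(4s)\big).
\]
Summing over $s\le r$ yields $K(4r)\le K(1)e^{2\lambda(1)/c_0}=K_*(\beta)$. This proves \eqref{eq:Kstar}.

If $\bc<\infty$, then \eqref{eq:lower} holds, so the corresponding state has $K(\infty)=\infty$ by \eqref{eq:Kfinite}. By \eqref{eq:Kstar}, this forces
\[
(2-\alpha)K_*(\bc)>\frac{c_0}6.
\]
For $\alpha=2$, this is impossible, and hence $\bc=\infty$. For $\alpha\in[1,2)$, it gives the lower bound in \eqref{eq:bc}, once we recall that $\bc\ge1/(2|J|)\ge c$. The upper bound in \eqref{eq:bc} was obtained from \eqref{eq:sumrule}.

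It remains to prove \eqref{eq:marginal}. Since $\bc=\infty$, the function $G_\beta$ is summable, and the upper bound follows from Theorem~\ref{thm:gap}. For the lower bound, let $\Exp{\cdot}'$ be the torus measure with the bond $\{o,x\}$ removed, and let $t=\beta J_L(x)\le\beta|J|$. All powers of $S_o\cdot S_x$ have nonnegative expectation, so
\[
G_{L,\beta}(x)=\frac{\Exp{(S_o\cdot S_x)\,e^{tS_o\cdot S_x}}'}{\Exp{e^{tS_o\cdot S_x}}'}\ge te^{-t}\Exp{(S_o\cdot S_x)^2}'\ge\frac{e^{-3\beta|J|}}N\,\beta J(x).
\]
In the last step, we used that the conditional density of $S_o$ given the other spins is at least $e^{-2\beta|J|}$. Letting $L\to\infty$ completes the proof of Theorem~\ref{thm:marginal}.\qed

\end{document}
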